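# Addable minor-closed classes of graphs: asymptotic enumeration and random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal G$ be a proper minor-closed class whose excluded minors are 2-connected. We prove that the number of labelled graphs in $\mathcal G$ with $n$ vertices is asymptotically $g\,n^{-\alpha}\gamma^n n!$, where $\alpha$ is $5/2$ or $7/2$, or $8/3$ if a critical equality holds. No description of the graphs in the class is assumed. When $\alpha\ne5/2$, almost every large 2-connected graph in $\mathcal G$ is built from a planar map, a bounded number of apex vertices, and small pieces attached to the apices and to at most three vertices of the map. As an application we show that $\alpha=5/2$ for graphs without a $K_t$ minor, for every large $t$. In particular, random connected $K_t$-minor-free graphs converge to the continuum random tree.

## 1. Introduction

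The number of labelled planar graphs on $n$ vertices is asymptotic to $c\,n^{-7/2}\gamma^n n!$ [GN], whereas for series-parallel graphs the power of $n$ is $n^{-5/2}$ [BGKN]. Giménez, Noy and Rué [GNR] set out to explain why these two terms keep appearing. They consider classes determined by their 3-connected members, and assume that the generating function of those members has a singularity of a prescribed kind. The outcome is $n^{-5/2}$, $n^{-7/2}$ or, at a critical point, $n^{-8/3}$.

To check this assumption one has to count the 3-connected members, which is rarely possible. For an arbitrary addable minor-closed class it is known that a growth constant exists [McD]. The subexponential term has been found for classes with an explicit decomposition, as in [DFKKR, CDNR], and recent general results still take the type of singularity as an input [KSW]. Noy [Noy] conjectured that a class containing all planar graphs cannot behave like series-parallel graphs. Georgakopoulos and Wagner [GW] disproved this by adding to the planar blocks a more numerous tree-like family.

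Our first result removes the assumption. The three terms found in [GNR] are the only possible ones, for every addable minor-closed class (Theorem 3.1). Moreover, planar maps are the only source of an exponent other than $5/2$ (Theorem 3.2). Our second result determines the exponent for $K_t$-minor-free graphs when $t$ is large: they behave like trees, and not like planar graphs (Theorem 8.1).

The proof marks three vertices in a block and tries to separate them. If a small set does so, we obtain a convolution inequality, in the spirit of the tree-graph bounds for percolation [AN] and of Madras' bound for lattice animals [Mad]. Otherwise there is a large flat wall between the marks. The pieces glued to the wall assign weights to the vertices and faces of a planar map, and these weights are either critical or subcritical. In the critical case the whole block is planar up to such pieces, and we can count it. The subcritical case is negligible. To prove this we cut the wall along nested curves and glue it back with twists. The idea comes from the fact that the peeling process of a random map has the same law for all peeling rules [Ang, Cur].

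Section 2 collects the tools we quote, and Section 3 states the main results. In Section 4 we decompose graphs along 3-cuts and count the planar decompositions. Sections 5 and 6 treat critical and subcritical walls, and Section 7 completes the proof. Section 8 deals with $K_t$-minor-free graphs.

## 2. Preliminaries

Throughout, $\mathcal G$ is a proper minor-closed class which is *addable*, that is, its excluded minors are 2-connected. A *block* is a 2-connected graph in $\mathcal G$ or a single edge. Let $g_n,c_n,b_n$ be the numbers of graphs, connected graphs and blocks in $\mathcal G$ on $n$ labelled vertices. Their exponential generating functions satisfy
$$G(x)=\exp C(x),\qquad xC'(x)=x\exp B'(xC'(x)).\tag{1}$$
The radius of convergence $R$ of $B(x)$ is positive [NSTW]. We fix $t$ with $K_t\notin\mathcal G$. Unspecified positive constants $c,C$ may depend on $\mathcal G$. We write $N(X)$ for the set of neighbours of $X$ outside $X$, and $N[X]=X\cup N(X)$.

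A *wall* of size $k$ is a subdivided hexagonal grid with $k$ horizontal and $k$ vertical paths. Its faces are *bricks*. Its *layers* are the concentric cycles around the central brick, numbered from the inside. Any selection of horizontal and vertical paths gives a coarser wall. If a wall in $G$ is large compared with a vertex set $Q$, then one component of $G-Q$ contains all but $O(|Q|^2)$ of its branch vertices. We call this component *big* and the others *small*.

A *rendition* of a graph in a surface obtains it from a hypergraph drawn there without crossings, with edges of size at most three, by substituting graphs for the edges. We use the following known results.

**(M1)** A graph in $\mathcal G$ of tree-width $k$ contains a wall of size $\Omega(k)$ [DH].

**(M2)** There is $a_0$ such that every wall of large size $k$ in $G\in\mathcal G$ has a subwall of size $\Omega(k)$ which is *flat* in $G-A$, for some $A$ with $|A|\le a_0$ [KTW]. Flat means that a set of vertices of the outer cycle, meeting every outer brick, cuts off a subgraph which contains the wall and has a rendition in a disc with these vertices on the boundary.

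**(M3)** For every $k$ there is $f$ with the following property [GST]. Suppose part of a graph is drawn in an annulus separating the rest, and contains $f$ concentric cycles crossed by $f$ disjoint rails. Then any $k$ disjoint paths with ends outside the annulus can be rerouted, keeping their ends, so that between the three middle cycles they use only the rails.

**(M4)** For every $k$ there is $s$ with the following property, a special case of [RS7]. Take a wall in a plane graph, and at most $k$ holes which are at least $s$ bricks away from each other and from the outer cycle. Each hole carries at most three terminals, linked to the outer cycle by disjoint paths. At most $k$ further terminals are ends of distinct horizontal paths. Then every graph with at most $k$ vertices and edges, drawn with these terminals in the disc with holes, is a rooted minor.

**(M5)** An $n$-vertex graph in $\mathcal G$ has $O(n)$ cliques, and so $O(n)$ edges [NSTW]. For every $\theta>0$, one can delete at most $\theta n$ vertices so that all components have $O(\theta^{-2})$ vertices [AST].

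## 3. Asymptotic enumeration

Set $S=RB''(R)$, with $S=\infty$ if $R=\infty$. The class is called *subcritical* when $S>1$.

**Theorem 3.1.** *Let $\mathcal G$ be a proper addable minor-closed class. In each case below, $b,c,g,\rho$ are positive constants.*

1. *If $S>1$, then $c_n\sim c\,n^{-5/2}\rho^{-n}n!$ and $g_n\sim g\,n^{-5/2}\rho^{-n}n!$.*
2. *If $S<1$, then $b_n\sim b\,n^{-7/2}R^{-n}n!$, $\ c_n\sim c\,n^{-7/2}\rho^{-n}n!$ and $g_n\sim g\,n^{-7/2}\rho^{-n}n!$.*
3. *If $S=1$, then $b_n\sim b\,n^{-7/2}R^{-n}n!$, $\ c_n\sim c\,n^{-8/3}\rho^{-n}n!$ and $g_n\sim g\,n^{-8/3}\rho^{-n}n!$.*

We do not know whether case (3) occurs for a minor-closed class. The theorem follows from the next statement, whose terminology is explained in Section 4.

**Theorem 3.2.** *If $R<\infty$ and $B''(R)<\infty$, then $b_n\sim b\,n^{-7/2}R^{-n}n!$ for some $b>0$. Moreover, almost every block $G$ on $n$ vertices has a set $A$ of at most $a_0$ vertices such that $G-A$ has a planar presentation whose contents have at most $n^{0.9}$ vertices each.*

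*Proof of Theorem 3.1.* Case (1) is the standard subcritical scheme [DFKKR]. Suppose $S\le1$, so that Theorem 3.2 applies. Let $\xi_1,\xi_2,\dots$ be independent with probability generating function $\exp(B'(Ru)-B'(R))$. Their mean is $S$, and $\mathbf P(\xi_1=k)\sim c\,k^{-5/2}$ by [CNW]. With $\rho=Re^{-B'(R)}$, Lagrange inversion in (1) gives
$$\frac{c_n}{n!}=\frac{R}{n^2}\,\rho^{-n}\,\mathbf P(\xi_1+\dots+\xi_n=n-1).$$
If $S<1$, the probability is asymptotic to $n\,\mathbf P(\xi_1=\lfloor(1-S)n\rfloor)$ by [Don]. If $S=1$, it is asymptotic to a positive multiple of $n^{-2/3}$, by the local limit theorem for the stable law of index $3/2$. Finally $g_n\sim e^{C(\rho)}c_n$, again by [CNW]. ∎

*Remark.* Known results now describe a random connected graph from any class with $S\neq1$. In case (1) its blocks have size $O(\log n)$, and with distances divided by $\sqrt n$ it converges to a multiple of the continuum random tree [PSW]. In case (2), the estimate for $b_n$ implies that it has a unique giant block, with $(1-S+o(1))n$ vertices [Stu].

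Until the end of Section 7 we assume that $R<\infty$ and $B''(R)<\infty$. The *weight* of a structure with $m$ labelled vertices is $R^m/m!$. We set
$$a_m=m^2\,b_mR^m/m!,\qquad\text{so that}\qquad\sum a_m<\infty .$$
A *tilt* is a non-decreasing function $\varphi$ with $\varphi(0)=1$, $\varphi(1)\le2$ and $\varphi(i+j)\le\varphi(i)\varphi(j)$. The *$\varphi$-weight* is the weight multiplied by $\varphi(m)$. Tilts other than $\varphi=1$ are needed only in one step of Section 7.3.

## 4. Skeletons

### 4.1. Decomposition along 3-cuts

Let $L$ be a 3-connected graph. A *lobe* is a non-empty vertex set $X$ with exactly three neighbours, its *terminals*, such that the *body* $L-N[X]$ is non-empty and connected. The body and each component of $X$ are adjacent to all three terminals.

Let $I\subseteq X$ be such that every component of $X-I$ has three neighbours. For each triple arising in this way, add to $L[I\cup N(X)]$ one vertex adjacent to the triple, which we call a *claw*. If the result can be drawn in a disc with the terminals on the boundary, then $I$ is an *expansion* of $X$. The lobe is *prime* if its only expansion is the empty set.

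**Lemma 4.1.** *Two prime lobes whose bodies meet are either nested, or disjoint and non-adjacent.*

*Proof.* Let $X,X'$ have terminal sets $Q,Q'$ and bodies $Y,Y'$. Put $a=|Q\cap X'|$ and $b=|Q\cap Y'|$, define $a',b'$ symmetrically, and let $c=|Q\cap Q'|$. The set $Y\cap Y'$ has at most $b+b'+c$ neighbours. Hence $b+b'+c\ge3$, and so $a+a'\le3$.

If $b=0$, then $Y'\subseteq Y$ and $X\subseteq X'$. So assume $b,b'\ge1$. If $a=a'=0$, then each component of $X$ avoids $Q'$ and has a neighbour in $Y'$, so $X\subseteq Y'$, as required.

Otherwise, say $a\ge1$. Every component of $X$ has neighbours in both $X'$ and $Y'$, so it meets $Q'$. Thus $a,a'\ge1$, and by symmetry we may assume $a'=1$. Then $X$ is connected and contains a single vertex $v$ of $Q'$. Each component of $X-v$ lies in $X'$ or in $Y'$, so its neighbours are $v$ and two terminals. Hence $\{v\}$ is an expansion, a contradiction. ∎

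A *presentation* of a graph $H$ consists of a 3-connected component $L$ of $H$, in the sense of Tutte, and a family of disjoint non-adjacent prime lobes of $L$. The remaining vertices of $L$ are the *nodes*, and we require at least four. When the nodes are deleted from $H$, each component has at most three neighbours.

The *cells* are the edges of $L$ between nodes and the terminal sets of the lobes. The *content* of a cell, of a node, or of the empty set consists of the components with exactly that neighbourhood. For a pair it also includes the edge of $H$, if present. The *torso* is the graph on the nodes in which every cell is a clique. It is 3-connected, and no cell separates it. The *claw graph* has instead a claw for each triple, and it is a minor of $H$. The presentation is *planar* if the claw graph is planar.

Conversely, take pairs and triples with a 3-connected torso which none of them separates, and substitute contents taken from presentations. The result is a presentation. To see that the new $L$ is 3-connected, note that each terminal has two neighbours in a prime lobe, since a unique neighbour would be an expansion. After deleting two vertices, every remaining vertex of a lobe still reaches a terminal. In the torso we lose at worst two nodes, or a node and an edge, or the edges of one triangle. None of these disconnects it.

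Now let $W$ be a large wall in $H$. Almost all its branch vertices lie in one 3-connected component $L$. A lobe of $L$ is *small* if its body is on the big side of its terminals. The bodies of small lobes meet, so by Lemma 4.1 the maximal small prime lobes form a presentation. We call it the *skeleton* of $H$ with respect to $W$.

**Lemma 4.2.**

1. *A presentation on $L$ with small lobes is the skeleton if and only if, in every small lobe whose terminals are nodes, the nodes form an expansion.*
2. *If $W$ is flat, then the claw graph of the skeleton is plane inside $W$, apart from a bounded number of outer layers.*
3. *Suppose two presentations of $H$ have at least $m$ nodes and contents of size at most $m/10$, where $m$ is large. If they differ, then a lobe of one contains a node of the other and has nodes of the other as terminals. This is impossible if both are planar.*

*Proof.* (1) Suppose the condition holds and a small prime lobe $X$ contains a node. By Lemma 4.1, each lobe of the presentation is inside $X$ or does not touch it. So the terminals of $X$ are nodes, and $X$ has a non-empty expansion, a contradiction.

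Conversely, let $X$ be a small lobe whose terminals are nodes of the skeleton, and let $I$ be a maximal expansion. The lobes left by $I$ are prime, since otherwise we could replace a claw by an expansion. By Lemma 4.1, each lies in a lobe of the skeleton. Contracting one component of each lobe of the skeleton, and deleting the others, turns the drawing for $I$ into the required drawing.

(2) Let $J$ be the subgraph with a rendition. Renditions pass to minors, so the 3-connected component of $J$ given by $W$ has a vertex set with planar claw graph and small complementary components. Take a maximal such set and argue as in (1). This shows that the skeleton of $J$ is planar. A small connected set with at most three neighbours meets boundedly many layers, so the skeletons of $J$ and $H$ agree away from the outer cycle.

(3) Both presentations use the same $L$, for otherwise all but two nodes of one would lie in a single content of the other. The bodies of their lobes meet, so the first claim follows from Lemma 4.1. In a planar presentation, the nodes in such a lobe form an expansion. ∎

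### 4.2. Irreducible maps

Given a plane claw graph, colour the nodes black. Put a white vertex in each face and join it to the nodes around the face. This gives a bipartite map whose faces are the cells: pairs become quadrangles and triples become hexagons.

Such a map is *irreducible* if it is simple and every 4-cycle bounds a face. Non-facial 4-cycles correspond to 2-cuts of the torso or to repeated pairs. By Whitney's theorem, a planar presentation therefore corresponds to an irreducible map on the sphere with at least four black vertices, unique up to reflection.

A *disc* is a map of this kind bounded by a simple cycle. Its *area* is its number of faces and its *perimeter* is the length of the cycle. A disc *in* a presentation has cells as faces, and includes all cells at each of its inner nodes. For a set $F$ of faces, $\partial F$ is the set of edges with exactly one side in $F$. We call $F$ *connected* if it is connected in the dual graph. *Filling* the holes of a connected set gives a disc of perimeter at most $|\partial F|$.

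Consider one side of a cycle in an irreducible map. An *ear* is a path of length at most three on that side which has only its two ends on the cycle. It is *bad* unless it has length three and its ends are consecutive on the cycle. The side is *tight* if it has no bad ear. A cycle of length at most four cannot enter both a tight side and the opposite side. Hence:

> Gluing a tight side to any irreducible map with a boundary of the same length gives an irreducible map.

For $p=2k\ge6$, the *cap* of perimeter $p$ has boundary nodes $u_1,\dots,u_k$, an inner cycle $v_1\dots v_k$, a hub adjacent to all $v_i$, and the edges $u_iv_i$ and $u_iv_{i+1}$. Its interior is tight. So every irreducible disc can be closed to an irreducible sphere by adding $2p$ faces.

### 4.3. Singularity analysis of $T(x,y,w)$

Let $T(x,y,w)$ count irreducible maps on the oriented sphere with at least four black vertices. It is exponential in $x$, which marks labelled black vertices, while $y$ marks quadrangles and $w$ marks hexagons. A point with $x,y>0$ and $w\ge0$ is *subcritical* if $T$ converges at $\lambda(x,y,w)$ for some $\lambda>1$. It is *critical* if it is not subcritical but is a limit of subcritical points.

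**Proposition 4.3.** *Near a critical point, $T=T_0+T_1\Delta^{5/2}$ with $T_0,T_1,\Delta$ analytic. At that point $T_1\ne0$, while $\Delta$ vanishes and has negative partial derivatives. If $w=0$, we regard $T$ as a function of $x,y$ only. Decreasing a non-zero coordinate of a critical point makes it subcritical.*

*Proof.* For $w=0$ we are counting 3-connected planar graphs, and the result is in [BGW]. In general we adapt the substitution method of Bouttier and Guitter [BG], who treat $x=1$. Define power series in $y,w$ by
$$U=y+xV^2+wx(1+U)^3(1+xV)^2,\qquad V=y+U^2+w(1+U)^2(1+xV)^3.\tag{2}$$
For $w=0$ this is, up to a change of variables, the system used in [BGW]. Put $p=x(1+U)$, $q=1+xV$ and $\kappa=(x(p+q-1)-wp^2q^2)/p$. Then (2) is equivalent to
$$\kappa(p-q)=p(x-1),\qquad \kappa p^2=x\left((p+q-1)^2-pq+x+xy\right).$$
Set
$$\xi=\frac{(1+ps)(1+qs)}{s},\qquad \omega(s)=(x-\kappa)s-wp^2q^2s^2+\frac{\kappa s}{1+ps}.$$
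Expanding at $s=0$ gives $\omega=\sum_{k\ge0}F_k\xi^{-k-1}$, where $F_0=F_1=x$ and $F_2=x+x^2+x^2y$. The next coefficient $F_3$ is a polynomial in $x,y,w,p,q$.

The involution $\bar s=1/(pqs)$ fixes $\xi$, and
$$\omega(s)+\omega(\bar s)=1-\lambda_1-\lambda_2\xi-w\xi^2-(1-x)/\xi\tag{3}$$
for some series $\lambda_1,\lambda_2$ without constant term. The product $\omega(s)\omega(\bar s)$ is a Laurent polynomial in $\xi$ with at most a simple pole at $0$. Multiplying (3) by $\omega(s)$ and extracting coefficients, we get for $k\ge1$
$$F_k=\sum_{i+j=k-1}F_iF_j+(1-x)F_{k-1}+\lambda_1F_k+\lambda_2F_{k+1}+wF_{k+2}.$$
This is Tutte's equation for bipartite maps with root face of degree $2k$, rooted at a black corner, with weights $\lambda_1,\lambda_2,w$ on inner faces of degree $2,4,6$. So $F_k$ counts these maps.

Collapse the outermost 2-cycles to edges, and then the outermost 4-cycles to faces. The values of $F_1$ and $F_2$ say that each edge receives weight $1$ and each quadrangle weight $y$. Thus $F_3$ counts irreducible maps, and $3T_w-F_3$ is a polynomial accounting for finitely many small maps.

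Next consider $(\partial_y\omega)\,d\xi/ds$, where the derivative in $y$ is taken at fixed $\xi$. It is rational in $s$. By (3) it has no pole at $-1/p$ and is $O(s)$ at infinity. At $0$ it is $-x^2s+O(s^2)$. So it equals $-x^2s$, and comparing the next coefficient gives
$$\partial_yF_3=3x^2(p+q).\tag{4}$$

The system (2) is positive, non-linear and strongly connected. By the Drmota–Lalley–Woods theorem [Drm, Chapter 2], near the boundary of their domain of convergence $U$ and $V$ have the form $f_0-f_1\sqrt\Delta$, with $f_1>0$ and $\Delta$ as in the statement. Inside this domain $F_3$ and $T(x,y,0)$ converge, and so does $T$. By (4), $T_{yw}$ has a square-root singularity on the boundary. Integrating once in $y$ and once in $w$ gives the result. ∎

## 5. Phases

### 5.1. Sites

Let $G$ be a 2-connected graph and $A$ a sequence of at most $a_0$ vertices, called *apices*. Take a presentation of $G-A$. A *decoration* is a content together with all its edges, including those to $A$. The decoration of a node includes the edges from that node to $A$, and the decoration of the empty set includes the edges inside $A$. The nodes of a decoration are its *terminals*. No single vertex separates an inner vertex of a decoration from its terminals and apices. In a map, the terminals of a hexagon are listed clockwise.

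Fix large constants $\ell_0$ and $h$, depending only on $\mathcal G$. The *colour* of a decoration records its number of terminals and the graphs with at most $\ell_0$ vertices of which it contains a subdivision, with terminals and apices fixed. Colours are taken up to rotation of the terminals, and there are finitely many of them.

The *basic* decorations are a single edge, a path of length two, and a bare node with any set of edges to $A$. A *palette* consists of the basic decorations and all decorations with certain given colours, having one, two or three terminals.

A *site* of a block $G$ consists of the following data.

- Apices $A$, and a wall $W_0$ of size $h$ in $G-A$.
- An irreducible disc containing $W_0$, in the skeleton of $G-A$ with respect to $W_0$.
- A subdisc $D$ inside the central brick, joined to the outer cycle of $W_0$ by five disjoint paths.
- A palette $P$ containing all decorations inside $W_0$. Every non-central brick must contain a decoration of each colour of $P$, and a neighbour of each apex.

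The skeleton depends only on $A$ and on the set $Z$ of branch vertices of $W_0$. In a block on $n$ vertices there are $n^{O(1)}$ choices for $(A,Z)$. A *phase* is a palette of some site.

The next two lemmas are a form of the irrelevant vertex argument of Robertson and Seymour [RS13]. Palettes are used in a similar way in [BST].

**Lemma 5.1.** *If a block contains a wall $W$ of large size $K$, then it has a site with $W_0\subseteq W$ whose disc $D$ contains a wall of size $\Omega(K)$.*

*Proof.* Apply (M2) and Lemma 4.2(2), and form $W_0$ from $h$ equally spaced horizontal and vertical paths. If some brick lacks a colour, or a neighbour of an apex, that occurs inside $W_0$, start again with a subwall in that brick. If an apex has no neighbour inside $W_0$, remove it from $A$ and start again with a slightly smaller wall, which is still flat. There are boundedly many rounds, and each loses a constant factor in size. At the end, let $D$ be the disc spanned by a subwall in the central brick. ∎

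**Lemma 5.2.** *In a site, replace $D$ by a plane hypergraph with the same boundary nodes, and give its nodes and edges any decorations from $P$.*

1. *The resulting graph is in $\mathcal G$.*
2. *If the new map is irreducible, then the graph is a block, its skeleton is obtained by the same replacement, and we again have a site.*

*Proof.* (1) By [RS20], $\mathcal G$ is defined by excluding the subdivisions of finitely many graphs. Suppose the new graph contains such a subdivision $M$. Call a vertex *special* if it is a branch vertex of $M$, or is adjacent in $M$ to a branch vertex or an apex. A decoration is special if it has a special inner vertex or belongs to a special node. There are boundedly many of these.

Deleting the apices and branch vertices from $M$ leaves boundedly many disjoint paths with special ends. As $h$ is large, the outer half of $W_0$ contains $f$ consecutive layers with nothing special on or between them. Replace the decorations there by edges and claws, apply (M3) with horizontal paths as rails, and restore the decorations. We may thus assume that $M-A$ crosses a closed curve around the inner half of $W_0$ only at nodes on distinct rails.

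Inside the curve, $M$ meets a non-special decoration only in paths joining terminals. Up to subdivision, this part of $M$ is therefore a plane graph of bounded size, together with subgraphs of bounded size of the special decorations.

We rebuild it as a minor in the original graph. For each special decoration that is not basic, use one of the same colour. For each edge from a basic node to an apex, use a decoration containing a neighbour of that apex, and extend the plane graph by an edge to one of its terminals. All these decorations can be chosen in bricks far apart. Their terminals are linked to the outer cycle because the torso is 3-connected. By (M4), the plane graph can be routed between them and the rails. Hence the original graph has a minor outside $\mathcal G$, a contradiction.

(2) Delete at most three nodes from the new torso, and consider a small component. If it touches the new disc, then it lies inside $W_0$, where we have an irreducible plane map. Otherwise it is a small component of the old torso too. So the new torso is 3-connected, no cell separates it, and Lemma 4.2(1) identifies the skeleton.

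After deleting one vertex of the graph, the nodes remain in one component. Every apex is still attached to it through some brick, and every inner vertex of a decoration still reaches a terminal or an apex. So the graph is 2-connected. ∎

For a phase $P$, let $\mathcal P_0$ be the set of decorations of the empty set which occur in sites with palette $P$. Any map on the sphere can be drawn inside $D$. Hence any map decorated from $P$, together with the apices and any member of $\mathcal P_0$, gives a graph in $\mathcal G$.

### 5.2. Weights

A *piece* is a graph with $s\ge2$ ordered unlabelled boundary vertices and $j$ labelled inner vertices, which becomes a block when a new vertex is joined to the boundary. It is determined by this block, the new vertex and an order on its neighbours. So the pieces with given $s$ and $j$, with or without a marked inner vertex, have total weight at most
$$s!\,R^{-s-1}a_{j+s+1}.\tag{5}$$

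Let $P$ be a phase. Let $d_j$ be the total weight of the decorations in $P\cup\mathcal P_0$ with $j$ inner vertices and up to three marks, no two in the same component. Take the marked components separately, and group the others by their neighbourhoods. By Lemma 5.2(1), this splits a decoration into boundedly many pieces. Summing (5) over the sizes of all pieces but the largest, we get
$$\sum d_j<\infty,\qquad d_j\varphi(j)\le C\sup_{m\ge cj}a_m\varphi(m),\tag{6}$$
where $C$ depends only on a bound for $\sum a_m\varphi(m)$.

Let $P_i(z)$ count the decorations in $P$ with $i$ terminals by inner vertices, the node itself being counted when $i=1$. By (6), these series are continuously differentiable on $|z|\le R$. Decorated spheres are counted by $T(P_1(z),P_2(z),P_3(z))$. The phase is *subcritical* or *critical* if the point $(P_1(R),P_2(R),P_3(R))$ is.

**Lemma 5.3.** *Every phase is subcritical or critical.*

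*Proof.* Otherwise $T(P_1(z),P_2(z),P_3(z))$ diverges at some $z<R$, even after $P$ is restricted to a suitable finite set containing the basic decorations. For a large map, most of the weight comes from decorations in which every apex is adjacent to at least two nodes, and these give blocks. By Lemma 4.2(3), a block on $n$ vertices arises $O(n^{a_0})$ times. So a derivative of $B$ diverges at $z<R$, which is impossible. ∎

### 5.3. Critical phases

**Proposition 5.4.** *If a site has a critical palette $P$, then its whole skeleton is planar, and all decorations of nodes and cells belong to $P$.*

*Proof.* We show that a defect could be planted at so many places of a large planar map that $B''(R)$ would diverge.

*Step 1: a family of discs.* Give maps the weights $x=P_1(R)$, $y=P_2(R)$, $w=P_3(R)$, and let $t_m$ be the total weight of spheres of area $m$. Proposition 4.3 and Karamata's theorem give $\sum_{m\le M}m^3t_m\sim cM^{1/2}$. Hence $\sum m^2t_m<\infty$ and $\sum_{m\ge M}mt_m=O(M^{-3/2})$.

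Call a disc of perimeter six a *pocket*. Closing it with a cap, we see that pockets of area at least $M$ have total weight $O(M^{-3/2})$. So the spheres of area between $M$ and $2M$ in which some pocket has between a quarter and a half of the faces have weight $O(M^{-3})$. After discarding all such spheres, $\sum m^3t_m$ still diverges.

In a remaining sphere of large area $m$, at least $m/7$ faces lie in a pocket of area at most two. Mark such a face, and take a maximal pocket of area less than $m/4$ containing it. Add one adjacent face. By maximality we obtain a disc of perimeter $8$ or $10$, and its complement $F$ contains no pocket of area greater than $m/2$.

Discs of perimeter at most $10$ with a marked face have finite total weight, since $\sum m^2t_m<\infty$. So for $k=4$ or $k=5$ there is a family $\mathcal F$ of discs of perimeter $2k$, in which no pocket has more than $70\%$ of the faces, such that
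$$\sum_{F\in\mathcal F}\operatorname{area}(F)^2\operatorname{weight}(F)=\infty.\tag{7}$$

*Step 2: planting.* Replace $D$ by a fixed annulus of single edges, tight at both boundaries and of inner perimeter $2k$. Choose it so that its $k$ inner boundary nodes are linked to the outer cycle of $W_0$ by disjoint paths. It can be made from the outer rings of two caps, joined by a well-linked 3-connected cylinder. Let $I$ be the set of inner boundary nodes, and let $O$ be the resulting decorated skeleton with $I$ deleted. The torso of $O$ is 3-connected.

Suppose $O$ has a plane drawing with all decorations in $P$. By Whitney's theorem, it agrees with the given drawing inside $W_0$ up to reflection. If it is reflected, then $P$ is closed under reflection, because every colour occurs in $W_0$. So we may assume that the drawings agree, and putting $D$ back proves the proposition.

Assume then that $O$ has no such drawing. Glue in a disc $F\in\mathcal F$ of large area $m$, and decorate it independently at random, with probabilities proportional to weights. By Lemma 5.2 we obtain a block and know its skeleton. Decorations have finite mean size. So with probability at least $1/2$ the block has $\Theta(m)$ vertices, all decorations have size $o(m)$, and all apices have degree $\Omega(m)$. We claim that each block arises $O(1)$ times in this way. By (7), this contradicts $\sum a_m<\infty$.

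*Step 3: multiplicity.* By (M5) there are $O(1)$ vertices of degree $\Omega(m)$, and so $O(1)$ choices for $A$.

Next, a lobe with $o(m)$ vertices whose terminal set $Q$ consists of nodes is small with respect to $W_0$. Otherwise its body $Y$ is small, and each linking path starting in $I\cap Y$ meets $Q$ outside $F$. Then $(Q\cap F)\cup(I\cap Y)$ has at most three nodes and cuts off all but $o(m)$ nodes of $F$ from its boundary. This gives a pocket with all but $o(m)$ faces of $F$, which is excluded. Small prime lobes contain no nodes, so by Lemma 4.2(3) the skeleton is determined by the block and $A$.

Finally, any two possible positions of $O$ share a node, since otherwise one would lie in the disc $F$ of the other. As $O$ is connected and its nodes have bounded degree, there are $O(1)$ positions. This proves the claim. ∎

## 6. Subcritical phases

In this section $\varphi$ is a tilt satisfying the following hypothesis. All estimates are uniform in $\varphi$.

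> **(H)** The sum $\sum a_m\varphi(m)$ is bounded by a fixed constant. For each subcritical phase, the total $\varphi$-weights of its decorations with one, two and three terminals are bounded by the coordinates of a fixed subcritical point.

This holds for $\varphi=1$. A set of blocks on $n$ vertices is *negligible* if its $\varphi$-weight is $O(n^{-r})$ for every $r$. Put $k=\lfloor(\log n)^{0.8}\rfloor$.

**Proposition 6.1.** *The blocks on $n$ vertices having a subcritical site whose disc contains a wall of size $20k$ are negligible.*

We first show that such a disc must expand. It follows that a random walk soon leaves the region covered by these discs. We then rearrange the disc so that any prescribed long walk stays inside it, and this produces too many blocks.

### 6.1. Expansion

Let $\varepsilon>0$ be a small constant. A block on $n$ vertices is *regular* if the disc $D$ of each of its subcritical sites satisfies:

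- **(R1)** every inner node lies in at most $(\log n)^2$ cells;
- **(R2)** every connected set $F$ of at least $(\log n)^{1.1}$ faces has $|\partial F|\ge\varepsilon|F|$.

**Lemma 6.2.** *Irregular blocks are negligible.*

*Proof.* Suppose a node lies in $d>(\log n)^2$ cells, and let $j=\lceil\log n\rceil$. Cut the cyclic sequence of cells into $j$ intervals. Replace the node by a wheel with $j$ rim vertices, giving one interval to each rim vertex and the old decoration of the node to one of them. The result is 2-connected, and it is in $\mathcal G$ by Lemma 5.2(1). Marking the hub and that rim vertex determines the original block and the intervals. So these blocks have $\varphi$-weight at most
$$C R^{-j}\binom{\lceil(\log n)^2\rceil}{j}^{-1},$$
which is negligible.

If (R2) fails, filling holes gives a disc of area $m\ge(\log n)^{1.1}$ and perimeter $p<\varepsilon m$. Replace it by a cap. This gives a block by Lemma 5.2(2), and three marked vertices identify the cap. Closing the removed disc by another cap and using (H), we see that the possible discs have total $\varphi$-weight at most $C^pe^{-cm}$. For small $\varepsilon$ the sum over $p$ and $m$ is negligible. ∎

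We also need a simple property of walls. If a connected set $F$ of faces inside a wall avoids the outermost layer and meets $r$ layers, then
$$|\partial F|\ge cr.\tag{8}$$
Indeed, either its boundary meets each of the outer $r/2$ of these layers, or $F$ contains one of them. In the second case the boundary meets $\Omega(r)$ disjoint paths from that layer to the outermost one.

### 6.2. The random walk

A node or cell is *$j$-deep* in a site if it lies inside the central brick of a wall in $D$ with $j$ layers. That brick may be arbitrarily large. Different sites could in principle draw the same cells in different ways. The next lemma rules this out.

**Lemma 6.3.** *There is a constant $s$ such that, if a node $v$ is $s$-deep in two sites with the same $(A,Z)$, then their maps agree around $v$ up to reflection.*

*Proof.* Let $D,D'$ be the two discs. Take a white vertex of $D'$ adjacent to $v$ and of degree at least three. Its neighbours form a cycle $\Gamma$ of the torso. This cycle is induced and non-separating, since it is a face in a plane part of a 3-connected graph. If $\Gamma$ stays inside the wall around $v$ in $D$, then it is a face of the torso there too.

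Otherwise $\Gamma$ crosses all $s$ layers of that wall. Choose $t(t-1)$ of its nodes, in order along $\Gamma$ and far apart in the wall, and join them in consecutive pairs by new edges. These edges do not cross in $D'$, so the new graph is in $\mathcal G$ by Lemma 5.2(1). But by (M4), their ends can be connected in $D$ by $t$ disjoint trees so as to form a $K_t$ minor, a contradiction.

So the faces of the torso at $v$ are the same in both discs, and they determine the map around $v$. ∎

Fix $(A,Z)$, and let $\mathcal X$ be the set of cells which are $k$-deep in some subcritical site with this $(A,Z)$. By Lemma 6.3, each cell of $\mathcal X$ has well-defined neighbours across its four or six sides. Consider the walk which crosses each side with probability $1/6$, stays put with the remaining probability, and is killed on leaving $\mathcal X$. Its transition matrix is symmetric.

**Lemma 6.4.** *In a regular block with $n$ large, this matrix has spectral radius at most $1-(\log n)^{-6}$.*

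*Proof.* Otherwise Cheeger's inequality gives a non-empty $Y\subseteq\mathcal X$ with $|\partial Y|\le C|Y|(\log n)^{-3}$. Apply (M5) to the claw graph of $Y$ with $\theta=(\log n)^{-5}$, and discard the cells at deleted vertices. By (R1) we discard $O(|Y|(\log n)^{-3})$ cells. Passing to one of the remaining components, we may assume that
$$|Y|=O((\log n)^{10}),\qquad |\partial Y|<|Y|(\log n)^{-2}.$$

Replace $Y$ by a subset maximizing $|Y|(\log n)^{-2}-|\partial Y|$, and then by a component on which this quantity is positive. Removing a subset $Y'$ cannot increase it. Hence
$$|\partial Y'|\le|Y'|(\log n)^{-2}+2e(Y',Y\setminus Y'),\tag{9}$$
where $e$ counts common sides.

Take a cell of $Y$, with a site and a wall in which it is $k$-deep. Let $Y_r$ be its component among the cells of $Y$ inside layer $r$. The neighbours of $Y_r$ in $Y$ lie in $Y_{r+2}$. Since $\log|Y|=O(\log\log n)$, some $r\in[k/3,2k/3]$ satisfies
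$$|Y_{r+2}|\le\left(1+O(\log\log n/k)\right)|Y_r|.$$
By (9), $|\partial Y_r|\le|Y_r|(\log n)^{-0.7}$. If $Y_r=Y$, then $|Y_r|>(\log n)^2$. Otherwise $Y_r$ meets $\Omega(k)$ layers, and (8) gives $|Y_r|\ge c(\log n)^{1.5}$. Both cases contradict (R2). ∎

### 6.3. Tight discs

From now on we call a subdisc of $D$ *tight* if its exterior is tight. We use the following observation.

> $(*)$ If $E\subseteq E'$ are discs and $E'$ is tight, then every shortest bad ear of $E$ lies in $E'$.

Indeed, an ear of $E$ that leaves $E'$ contains an ear of $E'$. So it has length three, and its ends are joined by an edge of $\partial E'$. Either this edge is on $\partial E$ and the ear is not bad, or the edge is itself a shorter bad ear.

Adding to a disc the region enclosed by a bad ear does not increase the perimeter. Hence a connected set of faces contained in a tight disc has a *hull*, the least tight disc containing it. The hull is obtained by filling holes and then repeatedly absorbing a shortest bad ear. Its perimeter is at most that of the set.

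Put $\ell=\lceil(\log n)^8\rceil$. Consider a regular block with a site and a wall as in Proposition 6.1, and a face $o$ at the centre of the wall.

**Lemma 6.5.** *Let $J$ be the smallest ball around $o$ in the dual graph with at least $10\ell/\varepsilon$ faces. Some tight disc inside layer $3k$ contains every face that shares a node with $J$.*

*Proof.* We start with a growth estimate. Let $H_j$ be the balls around a face in the dual graph of some connected set of faces. Let $F_j\supseteq H_j$ be increasing connected sets with
$$|F_{j+1}|\ge|F_j|+|\partial F_j|/12.$$
We claim that $|F_j|\ge e^{ck}$ by the time $H_j$ meets $k/2$ layers. Each step adds $O(1)$ layers. So by (8), $|F_j|\ge ck^2$ once $H_j$ meets $k/4$ layers. By (R2), each of the next $\Omega(k)$ steps multiplies $|F_j|$ by at least $1+\varepsilon/12$. This proves the claim.

Apply this to the balls around $o$ and their fillings, noting that $|H_j|\ge|\partial F_j|/6$. It follows that $J$ lies inside layer $k-2$. Let $Q$ be the filling of the set of faces sharing a node with $J$. It lies inside layer $k$, and by (R1) its perimeter is $O(\ell(\log n)^2)$.

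Among the discs inside layer $4k$ which contain $Q$, let $E$ have minimum perimeter and then maximum area. By (R2) its area is $O(\ell(\log n)^2)$. If $E$ does not meet layer $3k$, then it is tight, since a bad ear could be absorbed.

Suppose a face of $E$ meets layer $3k$, and let $H_j$ be the balls around it in the dual graph of $E$. As long as $H_j$ misses $Q$, let $F_j$ be the complement in $E$ of the component of $E\setminus H_j$ containing $Q$. By minimality of the perimeter, at least half of $\partial F_j$ is shared with that component, so the growth estimate applies. Since $H_j$ meets $k/2$ layers before reaching $Q$, we get $|E|\ge e^{ck}$, a contradiction. ∎

### 6.4. Twisting

*Proof of Proposition 6.1.* By Lemma 6.2 it suffices to consider regular blocks $G$. For each one fix a site, a wall and a face $o$ as above, with a root side of $o$.

We define tight discs $E_0\subset E_1\subset\dots\subset E_\ell$. Let $E_0$ be the hull of $o$. Given $E_i$, choose a boundary edge whose inner face is nearest to $o$ within $E_i$, breaking ties by a fixed rule that depends only on the rooted map $E_i$. Mark the black end of this edge. Let $E_{i+1}$ be the hull of $E_i$ together with the outer faces on the two boundary edges at the mark.

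While $J\not\subseteq E_i$, these faces share a node with $J$, so $E_{i+1}$ lies in the disc of Lemma 6.5. The perimeter of $E_i$ is at most $6+8i$. By (R2), $J\subseteq E_i$ would force $i>\ell$. So the sequence is well defined and lies inside layer $3k$.

A *twist* cuts along $\partial E_i$, rotates the exterior by an even number of steps, and glues it back. The nodes on the cycle stay with the interior, together with their decorations. Since the exterior is tight, the map remains irreducible. By Lemma 5.2(2) we obtain a block on the same $n$ vertices.

The *rings* between consecutive discs are unchanged by a twist, and we let each ring carry the mark on its inner boundary. By $(*)$, the tightness of a disc between $E_i$ and $E_{i+1}$ depends only on that ring. So after any sequence of twists, each $E_{i+1}$ is still the hull of $E_i$ and the two faces at the mark. The paths of the wall that avoid layer $4k$ are untouched, so the cells in and near $E_\ell$ remain $k$-deep.

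Now let $\omega\in\{1,\dots,6\}^\ell$ encode $\ell$ steps of the walk from $o$. We reassemble the rings in order, starting with $E_0$. Whenever the walk is about to cross the current boundary, we attach the next ring with its mark at the black end of the edge to be crossed. When the walk ends, we attach the unused rings and the exterior by any fixed rule. This gives a block $G_\omega$ in which the walk $\omega$ stays in $\mathcal X$.

We claim that $G$ is determined by $G_\omega$, $\omega$ and $n^{O(1)}$ further choices. These choices are $(A,Z)$, the oriented root side, and the original position of the exterior of $E_\ell$.

Indeed, suppose two sites of $G_\omega$ are compatible with these data. If they give the same disc at stage $i$, then they give the same mark. The next hull is found by examining paths of length at most three from the current boundary, and adding the cells that a closed curve separates from $W_0$. By Lemma 6.3, these operations give the same result in both sites. So all the rings and marks are determined, and gluing them by the original rule recovers $G$.

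By Lemma 6.4, in a regular block the proportion of words $\omega$ for which the walk from a given root stays in $\mathcal X$ is at most
$$\sqrt{|\mathcal X|}\,\left(1-(\log n)^{-6}\right)^{\ell}\le C\sqrt n\,e^{-(\log n)^2}.$$
Counting pairs $(G,\omega)$, the number of blocks $G$ under consideration is at most
$$n^{O(1)}\left(e^{-(\log n)^2}b_n+\#\{\text{irregular blocks on $n$ vertices}\}\right).$$
By (H) and Lemma 6.2, they are negligible. ∎

## 7. Proof of the main result

We count blocks on $n$ vertices with an ordered triple of marked vertices, repetitions allowed. Their total weight is $na_n$. Put $K=\lceil(\log n)^{0.9}\rceil$.

### 7.1. Separating three vertices

Call a connected vertex set $X$ *detachable* if another component of $G-N(X)$ is adjacent to all of $N(X)$. A *median* is a vertex set $\Omega$ such that each component of $G-\Omega$ is detachable and contains at most one mark.

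**Lemma 7.1.** *For large $n$, a marked block has either a median of size $O(K)$, or a site whose disc contains a wall of size $\Omega(K)$ and in which no component of a decoration contains two marks.*

*Proof.* A *branch* is a detachable set with at most $a_0+3$ neighbours and at most one mark. A wall *lies in* a branch $X$ if $X$ is the big component of $G-N(X)$.

Suppose some wall of size $K$ lies in no branch, and apply Lemma 5.1. If a component $X$ of a decoration contained two marks, then the big component of $G-N(X)$ would be a branch. So the second outcome holds.

Otherwise, choose a family of branches of minimum total size such that every wall of size $K$ lies in one of them. We claim they are disjoint and non-adjacent. Suppose $X_1$ and $X_2$ touch. They are not nested, so each meets the neighbourhood of the other. We have
$$|N(X_1\setminus N[X_2])|+|N(X_2\setminus N[X_1])|\le|N(X_1)|+|N(X_2)|,$$
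so we may assume that $X'=X_1\setminus N[X_2]$ has at most $a_0+3$ neighbours. Let $Y$ witness that $X_1$ is detachable. Then $Y\cup X_2$ is connected, avoids $N[X']$, and is adjacent to all of $N(X')$. So the components of $X'$ are branches. They can replace $X_1$, contrary to minimality.

Contract each branch of the family to a vertex. The result has no wall of size $K$, so it has tree-width $O(K)$ by (M1). In an optimal tree-decomposition, replace each contracted vertex by its neighbours and add the sets $N[X]$ as new bags. This gives a tree-decomposition of $G$.

Make its bags complete, and take a minimal triangulation of $G$ inside the resulting chordal graph. Let $\Omega$ be the maximal clique at the median of the three marks in a clique tree. The components left by a maximal clique of a minimal triangulation are detachable [BT], so $\Omega$ is a median. If $\Omega$ meets no branch of the family, then it has size $O(K)$. If it meets a branch $X$, then $\Omega\subseteq N[X]$, and $N(X)$ is a median. ∎

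**Lemma 7.2.** *Under (H), the marked blocks with a median of size $O(K)$ have $\varphi$-weight at most $n^{o(1)}\sup_{m\ge n/\log n}a_m\varphi(m)$.*

*Proof.* Contract components of $G-\Omega$ into $\Omega$, one at a time, as long as this creates a new edge inside $\Omega$. By (M5) this stops after $O(K)$ steps, and the remaining neighbourhoods are cliques. So the components have $O(K)$ distinct neighbourhoods. Contracting one component for each and using (M5) again, we see that their sizes add up to $O(K)$.

Take separately each marked component, and one unmarked component for each neighbourhood. Group the remaining components by neighbourhood. Each of these $O(K)$ parts is a piece, since its extra vertex can be obtained by contraction.

There are $e^{O(K\log K)}=n^{o(1)}$ choices for the graph on $\Omega$, the marks in it and the neighbourhoods. The factors $s!R^{-s-1}$ in (5) also multiply to $n^{o(1)}$. The largest piece has at least $n/\log n$ vertices, and summing over the sizes of the others costs $e^{O(K)}$. ∎

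### 7.2. Planar structures

A *planar structure* consists of a critical phase $P$, its apices, a member of $\mathcal P_0$, and an irreducible sphere decorated from $P$. It carries three marks, no two in the same component of a decoration. By Proposition 5.4, a critical site in Lemma 7.1 gives a planar structure.

**Lemma 7.3.** *Let $P$ be critical, and let $f(z)$ be a partial derivative of $T$ of order at most three, evaluated at $(P_1(z),P_2(z),P_3(z))$. Derivatives in $w$ are omitted if $P_3=0$. Then*
$$[z^n]f(z)=(\beta+o(1))\,n^{-1/2}R^{-n}$$
*for some $\beta\ge0$, and $\beta>0$ for $T_{xxx}$.*

*Proof.* The series $P_2$ has positive constant and linear terms, so $|P_2(z)|<P_2(R)$ when $|z|\le R$ and $z\ne R$. By Proposition 4.3, $f$ is continuously differentiable at these points.

The function $\Delta(P_1(z),P_2(z),P_3(z))$ is continuously differentiable up to $z=R$, where it has a simple zero. Hence
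$$f(z)=\beta\sqrt\pi\,(1-z/R)^{-1/2}+e(z),$$
where $e(z)=o(|z-R|^{-1/2})$ and $e'(z)=o(|z-R|^{-3/2})$. In Cauchy's integral for $e$ on $|z|=R$, estimate the arc $|\arg z|<1/n$ directly and integrate by parts on the rest. Both contributions are $o(n^{-1/2}R^{-n})$. ∎

The generating function of planar structures is a finite sum of products. Each product has one factor as in Lemma 7.3, a bounded power of $z$, and at most four series of decorations, whose weights are bounded by $d_j$. By (6), the planar structures on $n$ vertices have weight at most
$$Cn^{-1/2}+Cn^{1/2}\sup_{m\ge cn}a_m.\tag{10}$$

### 7.3. Proof of Theorem 3.2

*Step 1: upper bound.* Take $\varphi=1$. Lemmas 7.1 and 7.2, Proposition 6.1 and (10) give, for large $n$,
$$a_n\le Cn^{-3/2}+n^{-0.4}\sup_{m\ge n/\log n}a_m.$$
Induction applied to $\sup_{m\ge n}a_m$ gives $a_n=O(n^{-3/2})$.

*Step 2: there is a critical phase.* Suppose there is none. Fix $n_1$, let $\varphi(m)=e^{\eta\min(m,n_1)}$, and put
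$$M(\eta)=\sup_m m^{3/2}a_m\varphi(m),\qquad M_1=2M(0)+4.$$
By Step 1, $M(\eta)$ is finite and continuous in $\eta$.

Suppose $M(\eta)\le M_1$. By (6), the unmarked decorations of size $j$ have $\varphi$-weight $O(j^{-5/2})$. So their total $\varphi$-weights tend to the $P_i(R)$ as $\eta\to0$, uniformly in $n_1$. Thus (H) holds for $\eta\le\eta_0$, where $\eta_0>0$ does not depend on $n_1$. Since there are no planar structures, we obtain
$$a_n\varphi(n)\le n^{-2}+n^{-0.4}\sup_{m\ge n/\log n}a_m\varphi(m)\le2n^{-3/2}$$
for all $n\ge n_0$, where $n_0$ does not depend on $n_1$ or $\eta$.

Decrease $\eta_0$ so that $e^{\eta_0n_0}\le3/2$. Then, for $\eta\le\eta_0$, the bound $M(\eta)\le M_1$ implies $M(\eta)<M_1$. By continuity $M(\eta_0)<M_1$ for every $n_1$. So $a_n$ decays exponentially, contradicting the definition of $R$.

*Step 3: typical planar structures.* By Step 1 and (6), $d_j=O(j^{-3/2})$. By Lemma 7.3, the planar structures of a critical phase $P$ on $n$ vertices have weight $(\beta_P+o(1))n^{-1/2}$, with $\beta_P>0$. Apart from a set of weight $o(n^{-1/2})$, they have the following properties.

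1. *All decorations have at most $n^{0.9}$ vertices.* A larger decoration that is marked, or belongs to $\mathcal P_0$, contributes $\sum_{j>n^{0.9}}O(j^{-3/2}(n-j+1)^{-1/2})$. Any other can be replaced by a fixed decoration and placed back in $O(n)$ ways, so it contributes $\sum_{j>n^{0.9}}O(nj^{-5/2}(n-j+1)^{-1/2})$. Both sums are $o(n^{-1/2})$.
2. *There are at least $n^{0.99}$ nodes.* Given the map, the decorations are independent with finite mean size. With fewer nodes, the probability that they satisfy property 1 and have total size $n$ is $e^{-\Omega(n^{0.1})}$, by Bernstein's inequality.
3. *Every apex is adjacent to at least $n^{0.98}$ nodes.* This follows from property 2 and Chernoff's bound.
4. *The decorations do not all belong to a second critical phase $P'$.* Indeed $P\cap P'$ gives a subcritical point by Proposition 4.3, and we use property 2.
5. *Every node lies in at most $(\log n)^2$ cells.* The structures with properties 1–3 are blocks, and each block arises $n^{O(1)}$ times by Lemma 4.2(3). So the first part of the proof of Lemma 6.2 applies.

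Call such structures *good*. In a good structure the apices are exactly the vertices of degree at least $n^{0.98}$, and then Lemma 4.2(3) determines the nodes. The set of critical phases is invariant under reflection and under permuting the apices. So a marked block with a good structure has exactly $2\,a(P)!$ of them, where $a(P)$ is the number of apices.

*Step 4: conclusion.* A marked block without a good structure has a small median, or a subcritical site as in Proposition 6.1, or a planar structure that is not good. These have total weight $o(n^{-1/2})$. Therefore
$$\frac{n^3b_nR^n}{n!}=na_n\sim b\,n^{-1/2},\qquad b=\sum_{P\text{ critical}}\frac{\beta_P}{2\,a(P)!}.$$
The sum is finite, and $b>0$ by Step 2. Almost every marked block has a good structure, which proves the second statement of the theorem. ∎

## 8. Excluding a complete graph

The proof above gives a criterion: a class with no critical phase is subcritical. We apply it to $K_t$-minor-free graphs.

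**Theorem 8.1.** *For every sufficiently large $t$, the class of $K_t$-minor-free graphs is subcritical. Hence it has asymptotically $g\,n^{-5/2}\rho^{-n}n!$ graphs on $n$ vertices, where $g,\rho>0$ depend on $t$. A random connected graph in the class has largest block of size $O(\log n)$ and, with distances divided by $\sqrt n$, converges to a multiple of the continuum random tree.*

*Proof.* By Section 3 it is enough to prove $S>1$. Suppose $S\le1$. Then $B'(R)\le1$, and there is a critical phase $P$, say with $a$ apices. We show that the weight $R$ of a vertex is too small for this. Put $\Lambda=\log(1/R)$. Asymptotic notation now refers to $t\to\infty$, with absolute constants.

For $2\le j\le t-2$, let $\kappa_j$ be the total weight of connected graphs attached to all vertices of a fixed $K_j$, in such a way that the union is a block. The class is closed under gluing along cliques. In particular these graphs are pieces, and $\kappa_j$ is finite by (5).

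*A lower bound.* By Lemma 5.2(1), we can surround a decoration from $P$ by nodes adjacent to all the apices. Contracting them makes its terminals and apices a clique. In the same way $K_{a+4}$ is in the class, so $a\le t-5$. Hence every component of a decoration is counted by some $\kappa_j$. Writing $\sigma_i=\sum_j\binom{t-5}{j-i}\kappa_j$, we get
$$P_1(R)\le2^tRe^{\sigma_1},\qquad P_2(R)\le2e^{\sigma_2},\qquad1+P_3(R)\le e^{\sigma_3}.$$

There are $e^{O(m)}$ irreducible maps with $m$ black vertices, and each has at most $3m$ quadrangles and $2m$ hexagons. So at a critical point $x(1+y)^3(1+w)^2$ is bounded below by an absolute constant. It follows that
$$\sum_j\nu_j\kappa_j\ge\Lambda-O(t),\qquad \nu_j=\binom{t-5}{j-1}+3\binom{t-5}{j-2}+2\binom{t-5}{j-3}.\tag{11}$$
Put $\mu_j=\binom{t-2}{j-1}$. Then $\nu_j\le\mu_j-\binom{t-5}{j-4}$. In particular $\nu_j\le(1-\delta)\mu_j$ for $j>t/10$, where $\delta=1/2000$.

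*The size of $\Lambda$.* Let $m=\lfloor\frac12t\sqrt{\log_2t}\rfloor$. Almost all graphs on $m$ vertices are connected and have no $K_{t-1}$ minor [BCE]. Joining a root to all their vertices gives
$$1\ge B'(R)\ge2^{\binom m2-1}R^m/m!.$$
Hence $\Lambda=\Omega(t\sqrt{\log t})$, and the lower bound in (11) is $(1-o(1))\Lambda$.

*Large cliques.* Join a new vertex $v$ to $K_{t-2}$, and attach arbitrary sets of components to the cliques of sizes $2,\dots,t-2$ containing $v$. No other vertex is adjacent to all of $K_{t-2}$, so the construction is injective. With $\Sigma=\sum\mu_j\kappa_j$, this gives $\Sigma\ge\kappa_{t-2}\ge Re^{\Sigma}$. Hence $\Sigma\le(1+o(1))\Lambda$, and
$$\sum_{j>t/10}\nu_j\kappa_j\le(1-\delta+o(1))\Lambda.\tag{12}$$

*Small cliques.* Let $H$ be a connected graph with no $K_{t-1}$ minor and at most $t^2$ vertices, having $k_j(H)$ cliques of size $j$. Join a root to all of $H$, and attach sets of components to the cliques of $H$. Since $H$ is the neighbourhood of the root, $B'(R)\le1$ gives
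$$\sum_j\frac{k_j(H)}{|H|}\,\kappa_j\le\Lambda+\log|H|=(1+o(1))\Lambda.\tag{13}$$

First take $H=K_{2,\dots,2}$ with $r=\lfloor0.6t\rfloor$ parts. Its largest complete minor has at most $3r/2$ vertices. For $j\le t/10$,
$$\frac{k_j(H)}{|H|}=\frac{2^{j-1}}{j}\binom{r-1}{j-1}\ge\frac{1.1^{\,j-1}}{j}\,\mu_j.$$
So for a large absolute constant $j_0$, the terms with $j_0<j\le t/10$ contribute at most $\delta\Lambda/2$ to (11).

Next take for $H$ a typical graph on $m$ vertices. For $2\le j\le j_0$ we have $k_j(H)/m=\Omega(m^{j-1})$, while $\mu_j\le t^{j-1}$. By (13), these terms contribute $o(\Lambda)$.

Together with (12), this gives $\sum\nu_j\kappa_j\le(1-\delta/2+o(1))\Lambda$, which contradicts (11) for large $t$. ∎
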